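# Varieties with χ = 1 and trivial cohomological support loci

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify, in every dimension $g\ge2$, the varieties of maximal Albanese dimension with $\chi(\omega_X)=1$ whose higher cohomological support loci consist of the origin only. Besides theta divisors there are exactly three families, with Albanese maps of degree 2, 3 and 4. We also determine their bicanonical maps. This disproves, in every dimension, the conjectured description of varieties with $q=\dim X$, simple Albanese variety and non-birational bicanonical map.

## 1. Introduction

Let $X$ be a smooth complex projective variety of dimension $g\ge 2$ whose Albanese map $a:X\to A$ is generically finite onto its image. Put
$$V^i=\{\alpha\in \mathrm{Pic}^0X : H^i(\omega_X\otimes\alpha)\neq0\}.$$
The variety $X$ is *primitive* if $V^i$ is finite for all $i>0$. This is automatic when $A$ is simple. We call $X$ *strongly primitive* if $V^i\subseteq\{0\}$ for all $i>0$.

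### Previous results

- If $X$ is primitive, $\chi(\omega_X)=1$ and $q>g$, then $X$ is birational to a theta divisor. This is due to Hacon–Pardini [HP] and, in this form, to Barja–Lahoz–Naranjo–Pareschi [BLNP] and Lazarsfeld–Popa [LP].
- For $q=g\ge3$ I know of no earlier classification, nor of an explicit bound on $\deg a$.
- For surfaces with $p_g=q=2$, the case $K^2=4$ is known (see [AC]). Du–Jiang–Zhang [DJZ] classified the cases $K^2=5,6$ and showed that $V^1\ne\{0\}$ when $K^2=8,9$. These results do not cover $K^2=7$.
- Let $X$ be primitive, of general type, with non-birational bicanonical map. If $q>g$, then $X$ is birational to a theta divisor [BLNP, Theorem A]. If $q=g$ and $A$ is simple, then $\chi(\omega_X)=1$ by Zhang [Z, Theorem 1.1]. In the latter case it was conjectured that $X$ is birational to a double cover of a principally polarized abelian variety branched along a divisor in $|2\Theta|$. See [Z, Introduction]; the question is raised in [BLNP].

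### Three families

Let $L$ be an ample line bundle on a $g$-dimensional abelian variety $B$. Put $d=h^0(L)$, and let $G=K(L)$ be the group of translations preserving $L$.

For $d=1$, let $X_1$ be a double cover of $B$ branched along a divisor in $|L^2|$.

For $d=2,3$, let $x_i$ be a Schrödinger basis of $H^0(L)$, and put
$$\rho_\lambda(y)=(y_0^3+\lambda y_0y_1^2: y_1^3+\lambda y_0^2y_1)\qquad(d=2),$$
$$\rho_\lambda(y)=(y_0^2+\lambda y_1y_2:y_1^2+\lambda y_0y_2:y_2^2+\lambda y_0y_1)\qquad(d=3),$$
where $\lambda$ is such that $\rho_\lambda$ is a morphism. Let $X^\sharp\subset B\times\mathbb P^{d-1}$ be the closure of
$$\{(z,y): z\notin \mathrm{Bs}|L|,\ (x_0(z):\dots:x_{d-1}(z))=\rho_\lambda(y)\},$$
and put $X_d=X^\sharp/G$. For $g=2$ these are the surfaces of Chen–Hacon [CH] and Penegini–Polizzi [PP], in the form given by Alessandro–Catanese [AC].

### New results

**Theorem A.** *Let $X$ be strongly primitive with $\chi(\omega_X)=1$ and $q=g\ge2$. Then $\deg a=d+1$ with $d\in\{1,2,3\}$, and $X$ is birational to a variety $X_d$.*

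*Conversely, suppose $B$ is simple and $\lambda$ (or the branch divisor) is general. Then a smooth model of $X_d$ is strongly primitive, with $\chi=1$ and Albanese variety $B/G$. So all three families occur in every dimension $g\geq 2$.*

Together with the theorem on theta divisors, this classifies all strongly primitive varieties with $\chi=1$.

**Theorem B.** *Let $X$ be strongly primitive and of general type, with $A$ simple. Its bicanonical map is non-birational if and only if $X$ is birational to a theta divisor or falls under the case $d=1$ or $d=2$ of Theorem A. In particular, the conjecture above is false in every dimension $g\ge2$.*

**Corollary C.** *Let $S$ be a minimal surface of general type with $p_g=q=2$ and $V^1=\{0\}$. Then $S$ is birational to some $X_d$, and $K_S^2=d+3\le 6$. Hence every minimal surface with $p_g=q=2$ and $K^2=7$ has a cyclic étale cover of irregularity at least 3.*

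By Lemma 2.1, Theorem A also applies if $X$ is primitive and $H^1(X,\alpha)=0$ for all $\alpha\neq0$. This holds, for instance, if $A$ is simple and $\pi_1(X)$ is nilpotent. We do not classify primitive varieties whose loci $V^i$ contain nonzero points. Such surfaces exist [AC].

### Method

Ciliberto and Mendes Lopes [CM] pair opposite paracanonical divisors, $M_\eta+M_{-\eta}$, and study the resulting involution over $-1_A$. We use the same pairing in §8 to study the bicanonical map.

By theta-group equivariance, the multiplication law of the Albanese cover is a sum of terms that resemble these opposite pairs. This forces the involution to exist (§3), and the resulting symmetry bounds the degree (§§4–6). The Fourier–Mukai set-up comes from [CH] and the use of the theta group from [AC]. The use of $|K-L|$ and of the Hodge index theorem is related to [DJZ].

**Remark.** For $g=2$, Theorem B says that the Chen–Hacon surfaces with simple Albanese variety have non-birational bicanonical map. They have no pencil of genus 2 curves: its base would be rational, while such curves move in $A$ only by translation. They are therefore missing from [CM, Theorem 1.1]. The proof of [CM, Proposition 6.5] uses that every curve contracted by the map to the Kummer surface lies in a canonical divisor, and this need not hold for a curve contracted to a node. We use no result of [CM].

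Throughout, $\mathbb P(W)$ denotes the space of lines in $W$.

## 2. The algebra of the Albanese cover

**Lemma 2.1.** *Let $X$ be primitive, with $q=g$, $\chi(\omega_X)=1$, and $H^1(X,\alpha)=0$ for all $\alpha\ne0$. After translating $a$, there is a symmetric ample line bundle $L$ on $B=\mathrm{Pic}^0A$ such that*
$$a_*\mathcal O_X=\mathcal O_A\oplus\widehat L,\qquad a_*\omega_X=\mathcal O_A\oplus E,\qquad E=\widehat L^{\vee}.$$
*Here $\widehat L$ is the Fourier–Mukai transform. In particular, $X$ is strongly primitive.*

*Proof.* Write $a_*\omega_X=\mathcal O_A\oplus E$. The loci $V^i(E)$ are finite for $i>0$ and empty for $i\ge g-1$.

By results of Pareschi–Popa (see [BLNP, §2]), the transform of the derived dual of $E$ is torsion-free of rank $\chi(E)=1$. It is locally free outside a finite set, so it equals $L\otimes I_Z$ with $Z$ finite. Its sheaf $\mathcal Ext^{g-1}(-,\mathcal O)$ is, up to $(-1)^*$, the $(g-1)$-st cohomology sheaf of the transform of $E$. This sheaf vanishes, so $Z=\emptyset$.

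By Mukai inversion, and after replacing $L$ by $(-1)^*L$, the derived dual of $E$ is the transform of $L$. Since $E$ has positive rank, a general twist of $L$ has a section. So $L$ is ample. Translating $a$ twists $L$ by an arbitrary element of $\mathrm{Pic}^0B$, so we may take $L$ symmetric. ∎

Put $V=H^0(L)$, $d=\dim V$ and $n=d+1=\deg a$. If $d=1$, then $X$ is birational to a variety $X_1$. **From now on $d\ge2$.**

The bundle $\widehat L$ is simple. An intermediate field of $\mathbb C(X)/\mathbb C(A)$ would split it by the trace. Hence
$$\mathbb C(X)/\mathbb C(A)\ \text{ has no proper intermediate field.}\tag{1}$$

The pull-back of $\widehat L$ under the isogeny $\varphi_L:B\to A=B/G$ is $V\otimes L^{-1}$ [Mu, 3.11]. The group $G$ acts on it through the diagonal action of the theta group, of which $V$ is an irreducible representation.

Let $X'=X\times_AB$, and let $\pi:\bar X\to B$ be its Stein factorization. Then
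$$\pi_*\mathcal O_{\bar X}=\mathcal O\oplus (V\otimes L^{-1}),\qquad \pi_*\omega_{\bar X}=\mathcal O\oplus (V^*\otimes L).\tag{2}$$
The second sheaf is also the direct image of $\omega_{X'}$, so $q(X')=g$.

By (2), every section of $\pi^*L$ is uniquely of the form $u_v+x_\ell$ with $v,\ell\in V$. Here $x_\ell$ is the pull-back of $\ell$, and $u_v$ comes from the summand $V\otimes L^{-1}$. Likewise, the sections of $\omega_{\bar X}\otimes\pi^*L^{-1}$ are sections $y_e$ indexed by $e\in V^*$, and
$$H^0(\omega_{\bar X}\otimes\pi^*(L^{-1}\otimes\alpha))=0\qquad(0\ne\alpha\in\mathrm{Pic}^0B).\tag{3}$$

The trace-free part of the multiplication in (2) is a linear map
$$m:V\otimes V\longrightarrow H^0(L)\otimes V=V\otimes V .$$
It is symmetric in its two arguments and commutes with the theta group. For $x\in V^*$ put $m_x=(x\otimes1)\circ m$.

Let $Q\subset\mathbb P(V^*)$ be the closure of the image of $|L|$, and let $\hat Q$ be its affine cone. For $x\in\hat Q$ we get a commutative associative algebra
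$$R_x=\mathbb C\oplus V,\qquad v\cdot w=q_x(v,w)+m_x(v,w),$$
in which $V$ is the kernel of the trace. If $x$ is evaluation at $z\in B$, this is the algebra of the fibre $\pi^{-1}(z)$. Computing the trace of multiplication by $vw$ in two ways gives
$$(d-1)\,q_x(v,w)=\mathrm{tr}\big(m_x(v,\cdot)\circ m_x(w,\cdot)\big).\tag{4}$$

For general $x$ we have $R_x\cong\mathbb C^n$. Let $\epsilon_i$ be the primitive idempotents, let $u^i\in V^*$ be the restrictions of the characters, and put $y^i=\epsilon_i-\frac1n\in V$. The $y^i$ span $V$ and sum to zero. Trivialize $L$ at $z$, and trivialize $\omega_{\bar X}$ by the Jacobian of $\pi$. Then the values of $x_\ell,u_v,y_e$ at the $i$-th point of the fibre are $x(\ell),u^i(v),e(y^i)$.

**Lemma 2.2.**

1. *The system $|L|$ has no fixed divisor, and its general member is irreducible.*
2. *If $d\ge3$, then $\dim Q\ge2$.*
3. *If $g\ge3$ and $\dim Q=2$, then a general hyperplane section of $Q$ has geometric genus at most 1.*

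*Proof.* Let $r:\tilde B\to B$ resolve the base ideal, and let $\tilde L$ be the free part of $r^*L$. The algebras $R_x$ make $\mathcal O\oplus (V\otimes\tilde L^{-1})$ a finite $\mathcal O_{\tilde B}$-algebra with function field $\mathbb C(X')$.

Take a smooth model of $X'$ mapping to $\tilde B$. By duality, the direct image of its canonical sheaf is contained in $\omega_{\tilde B}\oplus (V^*\otimes\omega_{\tilde B}\otimes\tilde L)$. Pushing forward to $B$ and comparing with (2) gives $r_*(\omega_{\tilde B}\otimes\tilde L)=L$. So there is no fixed divisor.

The higher direct images of $\omega_{\tilde B}\otimes\tilde L$ vanish by relative Kawamata–Viehweg vanishing. By Serre duality, $H^i(\tilde L^{-1})=0$ for $i<g$. Hence a general $D\in|\tilde L|$ is smooth and connected. If $Q$ is a curve, it must therefore be a line, and $d=2$.

If $g\ge3$, the restriction $H^i(\mathcal O_{\tilde B})\to H^i(\mathcal O_D)$ is bijective for $i=1$ and injective for $i=2$. So $\bigwedge^2H^1(\mathcal O_D)\to H^2(\mathcal O_D)$ is injective, and $D$ dominates no curve of genus at least 2. ∎

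## 3. The involution

**Proposition 3.1.** *The tensor $m(v,w)\in V\otimes V$ is symmetric. Equivalently,*
$$x'(m_x(v,w))=x(m_{x'}(v,w))\qquad(x,x'\in V^*).\tag{5}$$
*Moreover, $-1_B$ lifts to an involution $\sigma$ of $\bar X$, which induces a birational involution of $X$.*

*Proof.* Choose lifts $U_\gamma\in GL(V)$ of the elements $\gamma\in G$. They form a basis of $\mathrm{End}\,V$ consisting of eigenvectors for conjugation by the theta group, with distinct characters. So equivariance of $m$ means
$$m=\sum_{\gamma\in G}c_\gamma\,U_\gamma\otimes U_\gamma^{-1}.$$

Let $\iota=(-1)^*$ act on $V$, and let $\tau$ exchange the factors of $V\otimes V$. Since $\iota U_\gamma\iota$ is proportional to $U_\gamma^{-1}$,
$$m':=(\iota\otimes\iota)\,m\,(\iota\otimes\iota)=\sum c_{-\gamma}\,U_\gamma\otimes U_\gamma^{-1}=\tau m\tau=\tau m .$$
Because $\iota$ preserves $\hat Q$, the tensor $m'$ defines a second commutative associative algebra $R'_x$ on $\mathbb C\oplus V$ for each $x\in\hat Q$. We show that $R'_x=R_x$ for general $x$.

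By (4),
$$(d-1)\,q_x(v,w)=d\sum_\gamma c_\gamma c_{-\gamma}\,x(U_\gamma v)\,x(U_\gamma^{-1}w).$$
This expression is unchanged when $c_\gamma$ and $c_{-\gamma}$ are exchanged. So $R_x$ and $R'_x$ have the same trace form.

Extend $x$ to $\mathbb C\oplus V$ by $x(1)=0$. Since $m'=\tau m$, the bilinear form $(r,s)\mapsto x(rs)$ is also the same in both algebras. Define $f\in R_x$ by $x=\mathrm{tr}(f\,\cdot\,)$. From $\mathrm{tr}(fr\cdot s)=x(rs)$ we see that multiplication by $f$ is the same operator in both algebras.

The functional $x$ is the fibre of the $G$-invariant evaluation map $V\otimes L^{-1}\to\mathcal O$. So $f$ is the restriction to the fibre of a rational function on $X$, which we also call $f$. This function is nonzero and has trace zero. By (1) it generates $\mathbb C(X)$ over $\mathbb C(A)$.

Thus the powers of $f$ span $R_x$, and the two multiplications agree. Since $\hat Q$ spans $V^*$, we obtain $m=m'=\tau m$. The equality $m=m'$ says that $(-1_B,\iota)$ is an automorphism $\sigma$ of $\bar X$. It normalizes $G$ and fixes $f$. ∎

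## 4. A holomorphic connection

Let $\Gamma\subset\mathbb P(V^*\oplus V^*)\times\mathbb P(V)$ be the closure of the set of points $([x,u^i],[y^i])$ with $x\in\hat Q$ general. It is irreducible, being a rational image of $X'$. We write its points as $(x,u,y)$.

At every such point, $u$ extends to a character of $R_x$, and
$$m_x(y,w)=u(w)\,y-\tfrac1d\,u(y)\,w\qquad(w\in V).\tag{6}$$
Indeed, both statements are closed conditions, and (6) follows from $\epsilon_iw=u^i(w)\epsilon_i$ and $u^i(y^i)=d/n$.

If $x=0$, then $V^2=0$ in $R_x$, so $u=0$. Hence $x\ne0$ everywhere on $\Gamma$, and $\Gamma\to Q$ is a generically finite morphism of degree $n$.

Let $\Lambda$ and $H$ be the hyperplane classes of the two factors, and let $h:\Gamma\to\mathbb P(V)$ be the second projection. The ample class $\Lambda+H$ has the two sections
$$s_0=u(y),\qquad s_1=x(y),$$
whose ratio $s_1/s_0$ is $\frac ndf$. Let $\Sigma=\{s_0=s_1=0\}$.

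**Lemma 4.1.** *Every complete curve $C\subset\Gamma\setminus\Sigma$ satisfies $n\,H\cdot C=(d-1)\,\Lambda\cdot C$.*

*Proof.* Take two points $(x,u,y)$ and $(x',u',y')$ of $\Gamma$. By (5), we may compute $(x\otimes x')\,m(y,y')$ from (6) at either point. This gives
$$u(y')\,x'(y)-u'(y)\,x(y')=\tfrac1d\,(s_0s_1'-s_0's_1).$$

Choose local holomorphic lifts $(x,u)$ and $y$ on the normalization of $C$, and write $\partial$ for the differential. Differentiate the identity in the primed variable along the diagonal. Substituting $(\partial x)(y)=\partial s_1-x(\partial y)$ and $(\partial u)(y)=\partial s_0-u(\partial y)$, we get
$$s_1\,u(\partial y)-s_0\,x(\partial y)=\tfrac{d-1}{2d}\,(s_1\partial s_0-s_0\partial s_1).$$
Since $s_0$ and $s_1$ have no common zero on $C$, the form
$$\vartheta=\frac{2d\,u(\partial y)-(d-1)\,\partial s_0}{s_0}=\frac{2d\,x(\partial y)-(d-1)\,\partial s_1}{s_1}$$
is holomorphic.

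Rescaling $(x,u)$ by a unit $\beta$ and $y$ by a unit $\kappa$ adds $n\,\partial\log\kappa-(d-1)\,\partial\log\beta$ to $\vartheta$. So these forms define a holomorphic connection on the line bundle $nH-(d-1)\Lambda$, which therefore has degree zero. ∎

## 5. The base locus

**Proposition 5.1.** *If $d\ge4$, then $h(\Sigma)$ is finite.*

*Proof.* Let $(e,e',b)$ be a point of $\Sigma$; recall that $e\neq0$. By (6),
$$m_e(b,w)=e'(w)\,b\qquad(w\in V).\tag{7}$$
By (5), $e(m_x(b,w))=x(b)\,e'(w)$ for all $x$. Taking $w=y^i$, and using (6) and $e(b)=0$, we obtain on $\bar X$
$$u_b\,y_e=x_b\,y_{e'}.$$
So the polar divisor $M_b$ of $u_b/x_b$, a Weil divisor on the normal variety $\bar X$, satisfies $M_b\le\mathrm{div}(y_e)$.

Suppose that $h(\Sigma)$ contains an irreducible curve.

**Step 1: a factorization.** For general $b,b'$ on this curve, the polar divisors on $X'$ are algebraically equivalent. Since $q(X')=g$, we have $M_{b'}-M_b\sim\pi^*\alpha$ for some $\alpha\in \mathrm{Pic}^0B$. The divisor $\mathrm{div}(y_e)-M_b+M_{b'}$ is effective, so $\alpha=0$ by (3).

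Hence the reflexive sheaves $\mathcal M=\mathcal O(M_b)$ and $\mathcal N=\pi^*L\otimes\mathcal O(-M_b)$ do not depend on the general point $b$. Parametrize a small general arc by $b=b(t)$. We can then write
$$x_b=\mu\nu,\qquad u_b=\mu'\nu,$$
where $\mu,\mu'\in H^0(\mathcal M)$ and $\nu\in H^0(\mathcal N)$ depend holomorphically on $t$. Dots will denote $t$-derivatives.

The divisors $\{b(t)=0\}$ sweep out an open subset of $B$. Choose a general $t$, and a point $z$ on the corresponding divisor which is a general point of $B$. Let $J\subset\pi^{-1}(z)$ be the set where $\mu$ vanishes, and let $J^c$ be its complement.

On $J^c$ we have $\nu=0$, hence $u_b=0$. On $J$ we have $y_e=0$. Neither $u_b$ nor $y_e$ vanishes on the whole fibre, so both $J$ and $J^c$ are nonempty. In particular the divisor of $\nu(t)$ moves with $t$, so $\dot\nu\notin\mathbb C\nu$.

**Step 2: a two-dimensional space.** Let $W$ be the space of those $\nu^*\in H^0(\mathcal N)$ for which $\mu\nu^*+\mu^*\nu$ is pulled back from $B$ for some $\mu^*\in H^0(\mathcal M)$. It contains $\nu$ and $\dot\nu$. We claim that $W=\langle\nu,\dot\nu\rangle$.

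For $\nu^*\in W$, write $\mu\nu^*=u_{v^*}+x_{\ell^*}$. This section is zero on $J$ and constant on $J^c$. So $v^*$ is a multiple of $\sum_{i\in J}y^i$.

If $v^*=0$, then $(x_{\ell^*}/x_b)\,u_b=\mu'\nu^*$ is a regular section. By (2), the function $x_{\ell^*}/x_b$ is then regular, hence constant, and $\nu^*\in\mathbb C\nu$. This proves the claim.

**Step 3: use of the symmetry.** Write
$$\mu\dot\nu=u_v+x_\ell,\qquad \dot\mu\nu=-u_v+x_{\dot b-\ell},\qquad \dot\mu\dot\nu=u_w+x_{\ell'}.$$
By Step 2, $v$ is a nonzero multiple of $\sum_{J}y^i$, so $u_v$ does not vanish on $J^c$. Hence $v$ and $b$ are linearly independent. We have
$$(u_v+x_\ell)(-u_v+x_{\dot b-\ell})=x_b\,(u_w+x_{\ell'}).\tag{8}$$
The trace-free part of (8) is the tensor identity
$$-m(v,v)+(\dot b-2\ell)\otimes v=b\otimes w .$$
By Proposition 3.1, $(\dot b-2\ell)\wedge v=b\wedge w$. Thus $v\wedge b\wedge w=0$, and
$$w=c_1v+c_2b$$
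for some constants $c_1,c_2$.

So $\dot\mu\dot\nu$ differs from $(c_2\mu'-c_1\dot\mu)\nu$ by a pull-back. Now $x_{\ddot b}=\mu\ddot\nu+2\dot\mu\dot\nu+\ddot\mu\nu$ shows that $\ddot\nu\in W=\langle\nu,\dot\nu\rangle$. This holds for general $t$, so all the $\nu(t)$ lie in a fixed pencil $\langle\nu_0,\nu_1\rangle$. We now take $(t,z)$ general with respect to this pencil as well.

**Step 4: the case $c_2\ne0$.** Let $F_1=\mathbb C(B)(\nu_0/\nu_1)\subset \mathbb C(X')$. The trace to $F_1$ splits the bundle $V\otimes L^{-1}$, and so gives a decomposition $V=V_1\oplus V_2$. Here $\mathbb C\oplus V_1$ corresponds to $F_1$ and $V_2$ to the kernel of the trace. In particular $m_x(V_1,V_2)\subset V_2$ for all $x$.

Since $\dot\nu/\nu\in F_1$, we have $v\in V_1$. By (8), $w\in V_1$, and hence $b\in V_1$. Now (7) shows that $e'$ vanishes on $V_2$.

So $y_{e'}$, viewed as a function by means of the Jacobian and a rational trivialization of $L$, is trace-orthogonal to $V_2$. It therefore lies in $F_1$, and so does $y_e=(x_b/u_b)\,y_{e'}$.

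The function $\nu_0/\nu_1$ is constant on $J^c$, so $y_e$ is constant on $J^c$. But $y_e$ vanishes on $J$, and its values on the fibre sum to zero. Thus $e=0$, a contradiction.

**Step 5: the case $c_2=0$.** By (8), $u_v/x_b$ is quadratic over $\mathbb C(B)$. The translates of $v$ under the theta group span $V$. So $\mathbb C(X')/\mathbb C(B)$ is Galois with group $(\mathbb Z/2)^r$, and $r\ge3$ because $n\ge5$.

Take an eigenbasis $v_\chi$ of $V$, indexed by the nontrivial characters, and write $u_\chi,x_\chi$ for the corresponding sections. For $\chi\ne\psi$, the tensor $m(v_\chi,v_\psi)$ is nonzero, symmetric, and lies in $V\otimes v_{\chi\psi}$. Writing $\doteq$ for equality up to a nonzero constant, we get
$$u_\chi u_\psi\doteq x_{\chi\psi}u_{\chi\psi}.$$
Applying this twice gives $u_\chi^2\doteq x_\psi x_{\chi\psi}$.

Choose four distinct nontrivial characters with product 1, and call the corresponding sections $x_1,\dots,x_4$. Then $x_1x_2\doteq x_3x_4$ and $x_1x_3\doteq x_2x_4$. Hence $x_2\doteq x_3$, contradicting linear independence. ∎

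## 6. The degree bound

**Theorem 6.1.** *We have $d\le3$.*

*Proof.* Suppose $d\ge4$. By Lemma 2.2, $\dim\Gamma=\dim Q\ge2$.

**$\Gamma$ is a surface.** The map $h$ is nonconstant. By Proposition 5.1, its general fibre misses $\Sigma$, and so contains no curve by Lemma 4.1. Thus $h$ is generically finite.

The preimage under $h$ of a general hyperplane also misses $\Sigma$. On this preimage two sections of an ample line bundle have no common zero, so it has dimension at most 1. Hence $\Gamma$ and $Q$ are surfaces, and Lemma 4.1 gives
$$n\,H^2=(d-1)\,H\cdot\Lambda>0.\tag{9}$$
Let $\delta=\deg Q$, so that $\Lambda^2=n\delta$. By (9) and the Hodge index theorem,
$$H\cdot\Lambda\ge(d-1)\delta,$$
with equality only if $H$ and $\Lambda$ are numerically proportional.

**The opposite inequality.** For $e\in V^*$, extended by $e(1)=0$, let $\Delta_e(x)$ be the determinant of the form $(r,s)\mapsto e(rs)$ on $R_x$, in a fixed basis $1,v_1,\dots,v_d$. Its entries are $0$, the constants $e(v_j)$, and the linear forms $e(m_x(v_j,v_l))$. So $\Delta_e$ is homogeneous of degree $d-1$ in $x$.

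In the basis $\epsilon_i$ the same form is diagonal, with entries $e(y^i)$. So $\Delta_e/\Delta_{e'}$ is the norm of the function $e(y)/e'(y)$.

Let $C$ be the normalization of a general hyperplane section of $Q$, and let $p:\tilde C\to C$ be the normalization of its preimage in $\Gamma$. The divisor $\mathrm{div}(\Delta_e)-p_*\mathrm{div}(e(y))$ on $C$ is independent of the general element $e$. Since the sections $e(y)$ have no common zero, this divisor is effective. Its degree is $(d-1)\delta-H\cdot\Lambda$.

So equality holds, and $nH\equiv(d-1)\Lambda$ numerically. The Cartier class $P=\Lambda-H$ therefore satisfies
$$P\equiv\tfrac2n\Lambda,\qquad P^2=\frac{4\delta}{n}\in\mathbb Z.\tag{10}$$

**The case $g\ge3$.** Let $\tilde Q$ be a resolution of $Q$. Sections of $\mathcal O_{\tilde Q}(1)$ pull back to sections of $L$, so $h^0(\mathcal O_{\tilde Q}(1))=d$. By Lemma 2.2 and Kawamata–Viehweg vanishing, $q(\tilde Q)\le g(C)\le1$. Restricting to $C$ gives
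$$d\ge1+(\delta+1-g(C))-q(\tilde Q)\ge\delta .$$
Also $\delta\ge d-2$, because $Q$ is nondegenerate. Since $d+1$ divides $4\delta$, the only possibilities are
$$(d,\delta)=(5,3),\ (7,6),\ (11,9).$$

In each case $d$ is a prime at least 5. The degree $t$ part of the coordinate ring of $Q$ is a representation of the theta group of weight $t$, so its dimension is divisible by $d$ whenever $d\nmid t$. Take three consecutive large values of $t$ prime to $d$. The second difference of the Hilbert polynomial gives $d\mid\delta$, a contradiction.

**The case $g=2$.** By Lemma 2.2, the base locus of $|L|$ is finite, so it has at most $L^2=2d$ points. The group $G$, of order $d^2>2d$, acts freely on it. So it is empty.

Choose a smooth model $S$ of $X'$ that maps to $\Gamma$ and on which $\sigma$ acts with no isolated fixed points. On $S$ the class $\Lambda$ is the pull-back of $L$, so (10) gives $P^2=8d/n$ on $S$. The fixed curve $R$ of $\sigma$ maps to 2-torsion points of $B$. Hence $P\cdot R=0$. Also $\sigma^*P\equiv P$.

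Let $\bar P$ be the push-forward of $P$ to the smooth surface $S/\sigma$. Then
$$2P^2=\bar P^2\equiv K_{S/\sigma}\cdot\bar P=(K_S-R)\cdot P\equiv P^2\pmod 2 .$$
So $8d/n$ is even. Since $n$ is prime to $d$, it divides 4, a contradiction. ∎

## 7. Proofs of Theorem A and Corollary C

### Normal forms

Let $d=2$ or $3$. By Lemma 2.2, $Q=\mathbb P(V^*)$. The image $Y$ of $\Gamma$ in $\mathbb P(V^*\oplus V^*)$ is the cover of $Q$ with fibres $\mathrm{Spec}\,R_x$. It is nondegenerate, of dimension $d-1$ and degree $d+1$.

For $d=2$, it is a twisted cubic. For $d=3$, it is a Veronese surface, a smooth scroll or a cone. The group $G=(\mathbb Z/3)^2$ would preserve a ruling of a scroll, and it would fix the vertex of a cone. Both are impossible, since $V^*\oplus V^*$ has no subrepresentation of dimension 1 or 2.

So $Y\cong\mathbb P^{d-1}$ in both cases, and $\omega_{Y/Q}\otimes\Lambda^{-1}=\mathcal O(1)$. The sections of this line bundle are the $y_e$, so $h$ identifies $Y$ with $\mathbb P(V)$.

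Thus $x=\rho(y)$ and $u=\rho'(y)$ for polynomial maps $\rho,\rho'$ of degree $5-d$. They are equivariant for the finite Heisenberg group up to a common character. The forms $s_0,s_1$ are independent semi-invariants for this character. Among binary quartics and ternary cubics, only the trivial character occurs twice. So $\rho$ is equivariant, and the equivariant morphisms of this degree are exactly the $\rho_\lambda$. Hence $X$ is birational to $X_d$.

### Existence

The case $d=1$ is immediate. Let $d=2$ or $3$, and let $B$ be simple.

Every nonzero effective divisor on $B$ is ample, so $|L|$ has no fixed divisor. If its image were a curve of degree $j\ge2$, then $L$ would be numerically divisible by $j$, and $j^g$ would divide $d$. So $B\dashrightarrow\mathbb P(V^*)$ is dominant.

We have $\rho_{\lambda*}\mathcal O\cong\mathcal O\oplus (V\otimes\mathcal O(-1))$, equivariantly. Substituting the sections of $L$ into its structure constants and descending, we get an algebra $\mathcal O_A\oplus\widehat L$ on $A=B/G$. Let $a:X\to A$ be a resolution of its spectrum, a priori possibly disconnected. It is birational to $X_d$, and
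$$a_*\omega_X=\mathcal O_A\oplus\mathcal F,\qquad \mathcal F\subset E.$$

A given divisor is the branch divisor of only finitely many $\rho_\lambda$. Indeed, it is the branch divisor of finitely many covers of degree $n$, each cover carries finitely many lifts of the $G$-action, and the centralizer of $G$ in $PGL(V)$ is finite. So for general $\lambda$, the branch divisor meets the open set over which $B\setminus \mathrm{Bs}|L|\to\mathbb P(V^*)$ is smooth and surjective. Therefore $a$ is branched along a divisor, and $c_1(a_*\omega_X)\ne0$.

Suppose $\chi(\omega_X)=0$. By the Green–Lazarsfeld theorems and the simplicity of $A$, all support loci of $a_*\omega_X$ would be finite. Its Fourier–Mukai transform would have finite support, forcing $c_1=0$. Hence $\chi(\mathcal F)\ge1$.

So $H^0(\mathcal F\otimes\alpha)=H^0(E\otimes\alpha)\cong\mathbb C$ for general $\alpha$. These twisted sections generate $E$, by the continuous global generation theorem of Pareschi–Popa (see [BLNP, §4]). Thus $\mathcal F=E$.

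Now $a_*\omega_X=\mathcal O_A\oplus E$ shows that $X$ is connected, that $q=g$, and that $a^*$ is injective on $\mathrm{Pic}^0A$. So $a$ is the Albanese map, and $X$ is strongly primitive with $\chi=1$. This completes the proof of Theorem A. ∎

### Proof of Corollary C

If the Albanese image of $S$ were a curve, it would have genus 2, and $V^1$ would be infinite. So Theorem A applies.

For $d=1$, the double cover has canonical singularities by Lemma 2.1, and $K_S^2=4$.

For $d=2,3$, the surface $X^\sharp$ is Gorenstein, with ample dualizing sheaf $L\boxtimes\mathcal O(1)$. By (2), this sheaf is locally generated by forms that are regular on a resolution. So $X^\sharp$ is the canonical model of $X'$. This gives $K_S^2=20/4=5$ for $d=2$ and $K_S^2=54/9=6$ for $d=3$.

Finally, the components of $V^1$ are torsion translates of subtori, by Simpson's theorem. If $K^2=7$, then $V^1$ contains a nonzero torsion point, and the associated cyclic cover has irregularity at least 3. ∎

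## 8. Proof of Theorem B

The case $q>g$ is [BLNP, Theorem A]. If $q=g$ and the bicanonical map is not birational, then $\chi=1$ by [Z, Theorem 1.1]. So it remains to examine the three families.

For $d=1$ we have $H^0(2K_X)=H^0(2\Theta)\oplus H^0(\Theta)$. A suitable lift of $-1$ acts trivially on this space, as is well known. Let $d=2$ or $3$.

**The degree is at most two.** This is the paracanonical argument of [CM]; compare also [Z].

For $\alpha\in B$, let $\theta_\alpha$ span $H^0(E\otimes\alpha)\subset H^0(\omega_X\otimes\alpha)$. With a suitable sign convention, its value at $(z,y)\in X^\sharp$ is $y(z+\alpha)$, where $y\in V$ is viewed as a section of $L$.

So for general $p\in X$, the divisor $D_p=\{\alpha:\theta_\alpha(p)=0\}$ is a translate of a general member of $|L|$. It is irreducible, and its linear equivalence class determines $a(p)$.

The products $\theta_\alpha\theta_{-\alpha}$ are bicanonical forms. If general points $p,p'$ have the same bicanonical image, then
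$$D_p\cup(-D_p)=D_{p'}\cup(-D_{p'}),$$
so $a(p')=\pm a(p)$. Also $f(p)=f(p')$, because $f$ is a ratio of canonical forms. The function $f$ is $\sigma$-invariant and separates the general fibre of $a$. Hence $p'\in\{p,\sigma p\}$.

**For $d=2$ the degree is two.** Here $X^\sharp$ is a hypersurface in $|L\boxtimes\mathcal O(3)|$. Bicanonical forms on $X'$ give sections of $\omega_{X^\sharp}^2=L^2\boxtimes\mathcal O(2)$. These extend to $B\times\mathbb P^1$, because $H^1(L\boxtimes\mathcal O(-1))=0$.

By Kempf's lemma [BL, Lemma 7.3.3],
$$H^0(L^2)=\sum_{\alpha\in B} H^0(t_\alpha^*L)\cdot H^0(t_{-\alpha}^*L).$$
Moreover $H^0(t_\alpha^*L)\otimes V^*=\bigoplus_{\gamma\in G}\mathbb C\,\theta_{\alpha+\gamma}$. Averaging over $G$, we find that the products $\theta_\alpha\theta_{-\alpha}$ span $H^0(2K_X)$.

Each product is an eigenvector of $\sigma$, and the eigenvalue $\pm1$ is independent of $\alpha$ by continuity. So the bicanonical map factors through $\sigma$.

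**For $d=3$ the map is birational.** Take a smooth model of $X'$ on which the map $h$ to $\mathbb P^2$ is a morphism. Let
$$c(y)=y_0^3+y_1^3+y_2^3+3\lambda y_0y_1y_2,$$
and let $\Omega$ be the rational 2-form on $\mathbb P^2$ with polar divisor $\{c=0\}$. It is $G$-invariant. The involution $\iota$ acts on $\mathbb P^2$ as a coordinate transposition composed with an element of $G$, so $\iota^*\Omega=-\Omega$.

The vector $x$ is a regular multiple of $\rho_\lambda(y)$. So the canonical form $\theta_0=x(y)$ vanishes along $h^*\{c=0\}$. For a general translation-invariant $(g-2)$-form $\zeta$ on $B$, the product
$$\theta_0\cdot(h^*\Omega\wedge\pi^*\zeta)$$
is therefore a nonzero, regular, $G$-invariant bicanonical form.

The form $\theta_0$ is a constant multiple of $f$ times the Jacobian, so $\sigma$ multiplies it by $(-1)^g$. It also multiplies $\pi^*\zeta$ by $(-1)^g$. So the displayed form is anti-invariant, while $\theta_0^2$ is invariant. Hence the bicanonical map separates $p$ from $\sigma p$.

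Finally, simple abelian varieties with a polarization of type $(1,\dots,1,2)$ exist in every dimension. The corresponding varieties $X_2$ have Albanese degree 3 and bicanonical degree 2, so they are counterexamples to the conjecture. ∎
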